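# The radius of convergence of a p-adic connection is piecewise monomial in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the radius of convergence of an integrable connection on a smooth p-adic analytic variety of any dimension is continuous and piecewise monomial. The same holds for all spectral radii. No Frobenius structure or condition on exponents is assumed. In contrast with the case of curves, we show that the remaining, non-spectral, radii need not be piecewise monomial. The main new tool is a Hartogs-type theorem: a continuous function that is subharmonic with integer slopes on every curve is piecewise linear.

## 1. Introduction

### Known results

On a Berkovich curve, the radii of convergence of a differential equation are continuous, piecewise monomial, and controlled by a locally finite graph. This is due to Baldassarri [Bal] for the smallest radius, and to Pulita [Pul], Poineau–Pulita [PP] and Kedlaya [Ke2] for all radii. It underlies the global theory, including the irregularity and Laplacian formulas of Bojković–Poineau [BP].

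In higher dimension, the best general results we know are the following.

* Baldassarri and Di Vizio [BDV] defined the radius of convergence. They proved that it is upper semicontinuous, and that it is continuous at the maximal point of a smooth formal model.
* Kedlaya and Xiao [KX] proved that the intrinsic radii are piecewise monomial on the skeleton of a polyannulus.

The second result concerns one given polyhedron inside the space. We prove finiteness on the whole space. This is a p-adic counterpart of Kedlaya's theorem that the irregularity of a complex meromorphic connection is a Cartier divisor on some blow-up [Ke3].

### Setting

Let $k$ be a complete nonarchimedean field of characteristic $0$ and residue characteristic $p>0$. We assume that $k$ is algebraically closed and spherically complete, with $|k^\times|=\mathbb R_{>0}$. Every complete field of mixed characteristic embeds in such a field, and radii of convergence do not change under extension of scalars.

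A real function on a $k$-analytic space is **PL** if every point has a neighbourhood that is a finite union of affinoid domains, on each of which the function is $q\log|f|$ with $q\in\mathbb Q$ and $f$ invertible. On a compact space, these are the functions given by vertical $\mathbb Q$-Cartier divisors on formal models [GM].

A **chart** consists of:

* a smooth affine $k$-variety $Z$ with an étale map $t:Z\to\mathbb A^n$;
* units $\lambda_1,\dots,\lambda_n\in\mathcal O(Z)^\times$;
* an affinoid domain $U\subset Z^{\rm an}$, defined by requiring finitely many generators of $\mathcal O(Z)$ to have absolute value at most $1$.

We require that, for every complete extension $L/k$ and every $x\in U(L)$, the polydisc $|t_j-t_j(x)|<|\lambda_j(x)|$ lifts along $t$ to a polydisc in $U_L$ through $x$. We give it the coordinates $u_j=(t_j-t_j(x))/\lambda_j(x)$, and write $D(x,\rho)$ for the polydisc $\max|u_j|<\rho$. The requirement always holds if the $\lambda_j$ are small constants.

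Let $E$ be a vector bundle of rank $r$ with integrable connection on an open neighbourhood of $U$. For $x\in U$, extend scalars to $\mathcal H(x)$ and set
$$R_i(x)=\sup\{\rho\le1:\ E\text{ has at least }r-i+1\text{ independent horizontal sections on }D(x,\rho)\}.$$
The **radius of convergence** is $R=R_1$. For $0<\rho<1$, let $x_\rho$ be the Gauss point of radius $\rho$ in $D(x,1)$. The **spectral radii** are
$$S_i(x,\rho)=\min(R_i(x_\rho),\rho).$$

### New results

**Theorem A.** *For every chart and every $E$ as above, the following hold.*

1. *The function $\log R$ is PL on $U$. In particular, $R$ is continuous.*
2. *For every $i$, the function $(x,z)\mapsto\log S_i(x,|z|)$ extends to a PL function on $U\times\{0<|z|\le1\}$.*

For example, the locus $\{R=1\}$ where $E$ is convergent is a finite union of affinoid domains, although it is defined by infinitely many inequalities.

There is a global form. A strictly semistable $k^\circ$-scheme $\mathcal X$ is locally étale over
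$$\operatorname{Spec}k^\circ[t_0,\dots,t_m,t_{m+1}^{\pm1},\dots,t_n^{\pm1}]/(t_0\cdots t_m-a),\qquad a\neq0.$$
This gives charts with $\lambda_j=t_j$. Their polydiscs agree on overlaps, because they lie in residue classes and every unit $f$ on $D(x,1)$ satisfies $|f/f(x)-1|<\rho$ on $D(x,\rho)$. So $R$ is globally defined. For curves it is Baldassarri's normalized radius.

**Corollary.** *Let $\mathcal X$ be proper and strictly semistable. For every integrable connection on its generic fibre, $\log R$ is given by a vertical $\mathbb Q$-Cartier divisor on an admissible blow-up of $\mathcal X$.*

Theorem A follows from a criterion that does not mention differential equations.

**Theorem B.** *Let $Z$ be a smooth $k$-variety, $X\subset Z^{\rm an}$ an open set, and $\varphi:X\to\mathbb R$ a continuous function. Suppose there is an integer $N\geq1$ such that, for every morphism $\gamma$ from a smooth algebraic $k$-curve to $Z$, the function $\varphi\circ\gamma$ is subharmonic with slopes in $\frac1N\mathbb Z$. Then $\varphi$ is PL.*

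The theorem for curves covers every $R_i$. That statement is false in higher dimension.

**Theorem C.** *There is an integrable connection of rank $3$ on $(\mathbb G_m\times\mathbb A^1)^{\rm an}$ such that, in the chart $\{0\le\log|s|\le1,\ |t|\le1\}$ with $\lambda=(s,1)$,*
$$\log R_3(s,0)=-1-\tfrac12(\log|s|)^2 .$$

Theorem A has two limits. First, $E$ must extend to a neighbourhood of $U$, which is automatic for algebraic connections and on proper varieties. Second, if the data are defined over a smaller field, continuity descends to that field, but we prove the PL statement only over $k$.

### Method

To prove Theorem B, we pass a curve of degree $O(M^{1-1/n})$ through $M$ independent generic points. On that curve, $\varphi$ depends on only $O(M^{1-1/n})$ real parameters. This forces a relation among its $M$ values, and the relation yields a formula for $\varphi$.

To apply Theorem B, we need one bound for the denominators of slopes on all curves. We obtain it by placing the graph of $\log R$ inside the corner locus of a Kedlaya–Xiao function attached to an auxiliary connection.

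Several ideas are borrowed. That convexity and integrality imply polyhedrality on $\mathbb R^n$ is the theme of [KX] and [KT]. Our auxiliary connection imitates the sheaf $\mathcal Hom(p_1^*E,p_2^*E)$ of Abbes–Saito [AS]. Lemma 4.1 is in the spirit of Azzouz's work on spectra [Az].

## 2. Subharmonic functions

We use potential theory on smooth Berkovich curves over algebraically closed complete fields [Th]. A continuous function $\psi$ is *subharmonic* if, on each affinoid domain $V$, it is bounded above by the harmonic function with the same values on the finite set $\partial V$. Equivalently, its Laplacian $\Delta\psi$, given by sums of outgoing slopes, is positive.

This property is local and stable under sums and maxima. Since $\partial V$ is finite, the defining inequality also passes to suprema and upper limits. Hence a continuous function obtained by these operations from functions $c\log|f|+(\text{harmonic})$, with $c>0$, is subharmonic. A continuous subharmonic function has finite slopes, is convex along the skeleton of an annulus, and is nondecreasing with the radius in a disc.

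We say that $\psi$ *has slopes in* $\frac1N\mathbb Z$ if it is piecewise affine with such slopes on every segment of finite length. For subharmonic $\psi$, convexity shows that it suffices to check this locally on a dense open subset of each segment.

Fix an affine variety $Z$ embedded in an affine space. Let $\mathcal P$ be the set of functions $\log\max(c,|g_1|,\dots,|g_l|)$, with $c>0$ and $g_j$ polynomials. Such a function has *degree* $\le d$ if all the $g_j$ do. A *curve of degree $e$* is a smooth connected curve $C$ with a finite map to $Z$, such that the hyperplane at infinity pulls back to a divisor of degree $e$ on the smooth completion $\overline C$.

**Lemma 2.1.** *Let $\psi$ be continuous and subharmonic on a curve of degree $e$. Suppose that, outside a compact set, it equals an element of $\mathcal P$ of degree $\le d$. Then $\Delta\psi$ has total mass at most $de$, and all slopes of $\psi$ have absolute value at most $de$.*

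*Proof.* The total mass is the sum of the slopes towards the points at infinity, which is at most $de$. Now restrict $\psi$ to a skeleton containing a given segment. For all but countably many $c$, the outward slopes at the boundary of $\{\psi\le c\}$ are nonnegative and add up to the mass of that set. So each is at most $de$. ∎

The next construction makes a local function global. Let $Q\subset X\subset Z^{\rm an}$, with $Q$ compact and $X$ open. Differences of elements of $\mathcal P$ form a group stable under maxima. It contains the constants and a proper function, and it separates points. It therefore contains a cutoff function $\chi=\chi_1-\chi_2$, with values in $[0,1]$, equal to $1$ near $Q$, and with compact support $Q'\subset X$.

Let $\psi$ be continuous on $X$, and let $B$ be an integer with $|\psi|<B$ on $Q'$. Put
$$\tilde\psi=\max(\psi+2B\chi_1,\ B+2B\chi_2)\ \text{ on }Q',\qquad \tilde\psi=B+2B\chi_2\ \text{ elsewhere}.\tag{2.1}$$
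The first term dominates near $Q$, and the second dominates near the boundary of $Q'$. So the construction preserves continuity, subharmonicity on curves, and integrality of slopes. It also applies to a function given only on the preimage of $X$ in a curve. Applying Lemma 2.1 to $\tilde\psi$ and $\chi_1$ gives the following.

**Lemma 2.2.** *Given $Q,X,e,B$, there is a constant $N_0$ with the following property. Let $C$ be a curve of degree $\le e$ over any algebraically closed complete extension of $k$. Let $\psi$ be continuous and subharmonic on the preimage of $X$, with $|\psi|<B$. Then the slopes of $\psi$ over $Q$ have absolute value at most $N_0$.* ∎

## 3. Proof of Theorem B

The statement is local. After multiplying $\varphi$ by $N$ and applying (2.1), we may assume that $Z$ is affine and irreducible, that $X=Z^{\rm an}$ and $N=1$, and that $\varphi$ agrees outside a compact set with an element of $\mathcal P$ of degree $\le d$.

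### Finitely many formulas

Call a subset $T\subset Z(k)$ *good* if $\varphi=q\log|f/g|$ on $T$, for some $q\in\mathbb Q$ and some $f,g\in\mathcal O(Z)$ without zeros on $T$.

**Proposition 3.1.** *The set $Z(k)$ is a finite union of good sets.*

*Proof.* Suppose not. Then some ultrafilter $\mathcal U$ on $Z(k)$ contains no good set. Let $Z'$ be the smallest closed subvariety with $Z'(k)\in\mathcal U$. It is irreducible. Its dimension, which we call $n$ in this proof, is positive because points are good.

Fix an integer $M$. Say that a property holds for *almost all* $\iota=(a_1,\dots,a_M)\in Z'(k)^M$ if it holds for $\mathcal U$-almost all $a_1$, for $\mathcal U$-almost all $a_2$, and so on, in that order. This defines an ultrafilter. Let ${}^*k$ and ${}^*\mathbb R$ be the corresponding ultrapowers. The field ${}^*k$ is algebraically closed and valued, with $\log|\cdot|$ taking values in ${}^*\mathbb R$.

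The maps $\iota\mapsto a_i$ and $\iota\mapsto\varphi(a_i)$ define elements $x_i\in Z'({}^*k)$ and $\varphi_i\in{}^*\mathbb R$. Every nonempty Zariski open subset of $Z'^M$ contains almost all $\iota$, so $(x_1,\dots,x_M)$ is a generic point of $Z'^M$. Let $\Omega$ be the algebraic closure of $k(x_1,\dots,x_M)$ in ${}^*k$, and put $\Gamma=\log|\Omega^\times|$.

**Step 1. The $\varphi_i$ are $\mathbb Q$-linearly independent in ${}^*\mathbb R/\Gamma$.**

Otherwise there are an index $j$, rational numbers $q_i,q$, and nonzero $f,g\in\mathcal O(Z'^M)$ such that
$$\varphi(a_j)+\sum_{i<j}q_i\varphi(a_i)=q\log|(f/g)(a_1,\dots,a_M)|$$
for almost all $\iota$. Fix $a_1,\dots,a_{j-1}$ so that this holds for almost all $(a_j,\dots,a_M)$, and drop them from the notation. Let $k'$ be the ultrapower of $k$ in the variables $a_{j+1},\dots,a_M$, and let $b$ be the point that these variables define. If $j=M$, take $k'=k$. For $\mathcal U$-almost all $a$, we have
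$$\varphi(a)+\text{constant}=q\log|f(a,b)/g(a,b)|,$$
with numerator and denominator nonzero.

The elements $f(a,b)$ and $g(a,b)$ lie in a fixed finite-dimensional $k$-subspace of $k'$. Since $k$ is spherically complete, such a subspace of any valued extension has a basis $(\beta_l)$ satisfying
$$\Big|\sum c_l\beta_l\Big|=\max|c_l||\beta_l|\qquad(c_l\in k)$$
[HHM, Proposition 12.1]. Write $f(a,b)=\sum f_l(a)\beta_l$ and $g(a,b)=\sum g_l(a)\beta_l$, with $f_l,g_l$ regular functions. On some set in $\mathcal U$, the two maxima are attained at fixed indices $l,l'$. On that set $\varphi-q\log|f_l/g_{l'}|$ is constant. As $|k^\times|=\mathbb R_{>0}$, the set is good, a contradiction.

**Step 2. A curve of small degree passes through many $x_i$.**

Take $M=m^n$, and choose a finite linear projection $\pi:Z'\to\mathbb A^n$. Polynomials of degree $<m$ in each variable $z_j$ interpolate arbitrary values uniquely on an $m\times\dots\times m$ grid. They therefore do so on the generic points $\pi(x_i)$. Subtracting from $z_j^m$ its interpolant gives polynomials $P_1,\dots,P_{n-1}$ of degree at most $nm$ that vanish at every $\pi(x_i)$.

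For a grid, $P_j$ depends only on $z_j$ and has simple roots. So the differentials $dP_j$ are independent at each grid point, and hence at each $\pi(x_i)$. It follows that the locus $\{P_j\circ\pi=0\text{ for all }j\}$ in $Z'_\Omega$ has dimension one at each $x_i$.

By Bézout's inequality, the degrees of its irreducible components add up to at most $(nm)^{n-1}\deg Z'$. Choose $m>(d+2)n^{n-1}\deg Z'$. Then some one-dimensional component, of degree $e$, contains
$$\ell>(d+2)e\ge de+2$$
of the points $x_i$. Let $C$ be its normalization, and lift these $\ell$ points to points $c_i\in C(\Omega)$.

**Step 3. The edge lengths of this curve lie in $\Gamma$.**

Mark on $\overline C$ the $c_i$ and the points at infinity. The moduli stack of stable pointed curves is proper [Kn] and $\Omega$ is algebraically closed. So this pointed curve has a stable model over the valuation ring $\Omega^\circ$.

The singular locus of the model, defined by the first Fitting ideal of the differentials, is finite, unramified and finitely presented over the strictly henselian ring $\Omega^\circ$. It is therefore a finite disjoint union of schemes $\operatorname{Spec}\Omega^\circ/(\tau_j)$, with $\tau_j\ne0$.

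The model, with this description of its singular locus, is defined over a finitely generated subring $A_0\subset\Omega^\circ$. The map to $Z$ and its divisor at infinity are defined over a finitely generated $k$-algebra $A_1\subset\Omega$ containing $A_0$ and the $\tau_j^{-1}$. The inclusion $A_1\subset{}^*k$ is represented by homomorphisms $A_1\to k$, and almost all of them send $A_0$ into $k^\circ$.

For almost all $\iota$, we thus get a $k$-curve $C_\iota$ of degree $e$, with points $c_{i,\iota}$ mapping to $a_i$, and with a stable pointed model. A node $uv=\tau$ has singular locus $\operatorname{Spec}k^\circ/(\tau)$. So the bounded edges of the associated skeleton $\Sigma_\iota$ have lengths $-\log|\tau_{j,\iota}|$. The skeleton also has one ray towards each marked point.

**Step 4. Counting parameters.**

The restriction of $\varphi$ to $\Sigma_\iota$ is subharmonic with integer slopes. By Lemma 2.1, its slopes are bounded by $de$, and its Laplacian is a sum of at most $de$ Dirac masses of weight one. Its slope is eventually zero along the ray towards $c_{i,\iota}$, because $\varphi$ is finite and continuous there.

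Record the position of each Dirac mass by its distance from an endpoint of its edge or ray. Fix a vertex $v$, and integrate the slope along a simple path from $v$ to $c_{i,\iota}$. This expresses $\varphi(a_i)-\varphi(v)$ as an integer combination of the edge lengths and of these at most $de$ distances. The coefficients are bounded independently of $\iota$, so they are constant for almost all $\iota$.

Pass to the ultrapower. The edge lengths lie in $\Gamma$. Hence our $\ell$ elements $\varphi_i$ span a subspace of ${}^*\mathbb R/\Gamma$ of dimension at most $de+1<\ell$. This contradicts Step 1. ∎

### From formulas to a PL function

**Lemma 3.2.** *Let $V$ be a reduced equidimensional affinoid space, and let $\psi_1,\dots,\psi_m$ be PL on $V$. If $\psi$ is continuous and $\psi(x)\in\{\psi_1(x),\dots,\psi_m(x)\}$ for all $x$, then $\psi$ is PL.*

*Proof.* After passing to a finite affinoid cover and rescaling, we may assume that $\psi_j=\log|f_j|$ and $\psi_1\le\dots\le\psi_m$. Then
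$$\psi=\psi_m+\sum_{j<m}\big[\min(\psi_{j+1},\max(\psi,\psi_j))-\psi_{j+1}\big].$$
So it suffices to treat the case $\psi(x)\in\{0,\log|f(x)|\}$, with $f$ a unit and $|f|\le1$.

The set $\{|f|<1\}$ is the tube of the closed subset $\{\tilde f=0\}$ of the reduction $\widetilde V$. The tube of a connected closed subset of $\widetilde V$ is connected [Du, Lemme 3.1.2]. So over each connected component of $\{\tilde f=0\}$, one of the two formulas holds throughout. Cover $\widetilde V$ by finitely many principal open sets, each meeting at most one component. Their preimages are affinoid, and on each of them $\psi$ is $0$ or $\log|f|$. ∎

*End of the proof of Theorem B.* It remains to remove the zeros and poles from the formulas of Proposition 3.1. Let $V$ be an affinoid neighbourhood of a given point, contained in a Zariski open set with étale coordinates. For small $\varepsilon_1$, the operators $\varepsilon_1^{|\alpha|}\partial^\alpha/\alpha!$ have norm at most $1$ on $\mathcal O(V)$. Then $V$ contains the open polydisc of radius $\varepsilon_1$ about each $x\in V(k)$.

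Let $B$ bound the oscillation of $\varphi$ on $V$, and put $\varepsilon=\varepsilon_1\exp(-B-1)$. On a line through $x$, the value of $\varphi$ at the Gauss point of radius $\rho<\varepsilon_1$ is convex and nondecreasing in $\log\rho$, with integer slopes. It is therefore equal to $\varphi(x)$ for $\rho\le\varepsilon$. Applying this at both ends of a line joining two points, we see that $\varphi$ is constant on the $k$-points of the closed polydisc of radius $\varepsilon$ about $x$. By continuity, $\varphi(x)=\varphi(x_\varepsilon)$, where $x_\varepsilon$ is the Gauss point of that polydisc.

Let $q_j\log|f_j/g_j|$ be the formulas of Proposition 3.1. By density of $k$-points, $\varphi$ equals one of them at each Berkovich point where no $f_jg_j$ vanishes. This applies to $x_\varepsilon$. For nonzero $f\in\mathcal O(Z)$, we have
$$\log|f(x_\varepsilon)|=\log\max_\alpha\big(|\partial^\alpha f(x)/\alpha!|\,\varepsilon^{|\alpha|}\big).$$
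The right side is PL on $V$, since the terms tend uniformly to zero and have no common zero. So at each point of $V(k)$, and by continuity at each point of $V$, the function $\varphi$ equals one of finitely many PL functions. Lemma 3.2 completes the proof. ∎

## 4. A limit formula for intrinsic radii

Put $\omega=|p|^{1/(p-1)}$. Let $K/k$ be complete, let $\mathcal F$ be the completion of $K(s)$ for a Gauss norm, and put $\theta=s\partial_s$. A differential module $V$ of rank $r$ over $\mathcal F$ has $r$ *intrinsic radii* in $(0,1]$. We use three facts from [Ke1].

* **(D1)** The intrinsic radii are the radii of convergence on the generic open disc of radius $|s|$, divided by $|s|$. The module is canonically a direct sum of *pure* modules, each having a single radius. (Theorems 11.9.2 and 10.6.2.)
* **(D2)** If a cyclic vector is killed by $\theta^r+\dots+a_0$, then the radii truncated at $\omega$ are the numbers $\omega/\max(1,|\xi|)$, where $\xi$ runs over the roots of $T^r+\dots+a_0$. (Corollary 6.5.4.)
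* **(D3)** Under pushforward by $s\mapsto s^p$, a radius $\rho\le\omega$ gives $p$ copies of $|p|\rho$. A radius $\rho\ge\omega$ gives $\rho^p$ and $p-1$ copies of $\omega^p$. (Theorem 10.5.1; see also [BP].)

We also allow $\mathcal F$ to be a Gauss completion of $K(s_1,s_2)$, with both derivations acting on $V$ and commuting. Each derivation preserves the decomposition (D1) for the other. A summand that is pure for both has as its intrinsic radius the smaller of its two radii [KX, §1].

In either case, let $f_1\ge\dots\ge f_r$ be the negative logarithms of the intrinsic radii, and put $\theta^{[\alpha]}=s^\alpha\partial^\alpha/\alpha!=\prod_j\binom{\theta_j}{\alpha_j}$.

**Lemma 4.1.** *For any finite generating set $(\mathbf e_l)$ of $V$ and any norm on $\bigwedge^iV$,*
$$f_1+\dots+f_i=\lim_{M\to\infty}\frac1M\log\max_{|\alpha_j|\le M,\ l_j}\big|\theta^{[\alpha_1]}\mathbf e_{l_1}\wedge\dots\wedge\theta^{[\alpha_i]}\mathbf e_{l_i}\big|.$$

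*Proof.* Let $\Lambda$ be the $\mathcal F^\circ$-span of the $\mathbf e_l$. Let $\Lambda_M$ be the span of the $\theta^{[\alpha]}\Lambda$ with $|\alpha|\le M$. By Leibniz's rule, the maximum in the statement is the largest norm of a wedge of $i$ elements of $\Lambda_M$. Changing $\Lambda$ changes it by a bounded factor.

It therefore suffices to treat a summand that is pure for each derivation, of intrinsic radius $e^{-f}$, and to show that $\Lambda_M$ lies between two balls of radii $e^{Mf+o(M)}$. The upper bound follows from the definition of the radius by the spectral norm. The lower bound is trivial if $f=0$. Otherwise we work with one derivation $\theta$ whose radius is $e^{-f}$.

For $0<\rho<1$, define $\mu(\rho)=\omega/\rho$ if $\rho<\omega$, and $\mu(\rho)=|p|\mu(\rho^p)$ otherwise.

*Claim: if all radii are at most $\rho$, then $\theta$ is invertible and $\theta^{-1}$ has spectral radius at most $1/\mu(\rho)$.*

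Suppose first that $\rho<\omega$, so that $\mu=\mu(\rho)>1$. Take a cyclic vector $\mathbf e$, and give $V$ the norm for which the $\theta^j\mathbf e$, $0\leq j<r$, are orthogonal of norms $\mu^j$. By (D2), $|a_j|\mu^j\le|a_0|$, so the inverse of the companion matrix has norm at most $1/\mu$. The operator $\theta$ differs from that matrix by an operator of norm at most $1$, and the claim follows. If $\rho\ge\omega$, the Frobenius pushforward has radii at most $\rho^p$ by (D3), and its Euler operator is $\theta/p$. The claim follows by induction.

Now put
$$g(\mu)=\int_{\mathbb Z_p}\log\max(\mu,|z|)\,dz-\log\omega .$$
We have $g(\mu)=\log(\mu/\omega)$ for $\mu\ge1$, and $g(|p|\mu)=g(\mu)/p$ for $|p|\mu\le1$. Hence $g(\mu(\rho))=-\log\rho$.

Take $\mu=\mu(e^{-f})$. For $l\in\mathbb Z$, the operator $\theta-l$ is conjugate to $\theta$ by $s^l$. Consider the commutative Banach algebra generated by $\theta$ and all the $(\theta-l)^{-1}$. At each point of its Berkovich spectrum, the value $\xi$ of $\theta$ satisfies $|\xi-l|\ge\mu$ for all $l$.

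Let $m$ be a large power of $p$, and let $l_0\in\{0,\dots,m-1\}$ be closest to $\xi$. Then $|\xi-l|\ge\max(\mu,|l-l_0|)$ for $0\le l<m$. Therefore, uniformly in $\xi$,
$$\frac1m\log\Big|\binom\xi m\Big|\ge g(\mu)-o(1)=f-o(1).$$
Given $\varepsilon>0$, the spectral radius formula [Ber, Theorem 1.3.1] now gives an $m$ such that $P=\binom\theta m$ satisfies $\|P^{-\nu}\|=O(e^{-\nu m(f-\varepsilon)})$. The polynomial $P^\nu$ is integer-valued of degree $\nu m$, so $P^\nu\Lambda\subset\Lambda_{\nu m}$. This proves the lower bound. ∎

## 5. Continuity and subharmonicity

### Enlarging the chart

By Noether normalization for overconvergent functions [GK, §1], there are an affinoid neighbourhood $W$ of $U$, on which $E$ is defined, and a finite map $\pi$ from $W$ onto a closed $n$-dimensional polydisc of radius $e^\beta>1$, such that $U$ is the preimage of the unit polydisc. The map is flat because $W$ is smooth. Put
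$$h=\log\max(1,|\pi_1|,\dots,|\pi_n|),\qquad X=\{h<\beta\},\qquad Q=\{h\le\beta/2\},\qquad X'=\{h<\beta/2\}.$$
The sets $X$ and $X'$ are open in $Z^{\rm an}$.

Let $\|\cdot\|_a$ be the supremum norm on $\{h\le a\}$. For $f\in\mathcal O(W)$, we have $\|f\|_a=\max_j\|c_j\|_a^{1/j}$, where the $c_j$ are the coefficients of the characteristic polynomial of $f$. So $\log\|f\|_a$ is convex in $a$.

Put $\partial^{[\alpha]}=\lambda^\alpha\partial^\alpha/\alpha!$. Cauchy's estimate gives $\|\partial^{[\alpha]}f\|_0\le\|f\|_0$. For some integer $A>0$, we also have $\|\partial^{[\alpha]}f\|_\beta\le e^{A\beta|\alpha|}\|f\|_\beta$. Set $\delta=e^{-Ah}$. Convexity gives
$$|\partial^{[\alpha]}f(x)|\,\delta(x)^{|\alpha|}\le\|f\|_0^{1-h(x)/\beta}\,\|f\|_\beta^{h(x)/\beta}.$$
So Taylor expansion at any $x\in W$ defines a map $u\mapsto x\oplus u$ from the open polydisc of radius $\delta(x)$ to $W$, with $t(x\oplus u)=t(x)+\lambda(x)u$. Taking $f=\pi_j$ shows that $h(x\oplus u)\le h(x)$.

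Using these polydiscs, we define $R_i(x)\le\delta(x)$, and $S_i(x,\rho)$ for $\rho<\delta(x)$, on all of $W$. On $U$ nothing changes.

### Generic lines

**Lemma 5.1.** *Let $\mathcal E$ be an integrable connection on an open polydisc $\max|u_j|<\rho$ over a complete field $L$. Let $L'$ be the completion of $L(v_1,\dots,v_n)$ for the Gauss norm with all $|v_j|=c$. Then $\mathcal E$ and its pullback to the disc $|w|<\rho/c$ by $u=vw$ have the same number of independent horizontal sections.*

*Proof.* The derivations $\partial/\partial v_j$ act on the pullback and commute with $\partial_w$. So they preserve the subspace of $\mathcal E(0)\otimes L'$ formed by initial values of horizontal sections. They must then kill the reduced echelon basis of this subspace, which is therefore defined over $L$. For an initial value defined over $L$, the formal solution converges on the line if and only if it converges on the polydisc, by the definition of the Gauss norm. ∎

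Let $u,v$ be $n$-tuples of indeterminates. Pull $E$ back by $x\oplus(u+vs)$ to the Gauss completion of $\mathcal H(x)(u,v,s)$ with $|u_j|=|v_j|=\rho$ and $|s|=1$. Call the resulting $\partial_s$-module $V_{x,\rho}$. The pair $(u+vs,v)$ is again generic for the Gauss norm. So Lemma 5.1 and (D1) show that the intrinsic radii of $V_{x,\rho}$ are the numbers $S_i(x,\rho)/\rho$.

Fix generators $\mathbf e_l$ of $E$ and $\mathbf e_j^*$ of $E^\vee$ on $W$. We measure exterior products by the minors of their pairings with the $\mathbf e_j^*$. For $y<\log\delta(x)$, put
$$F_i(x,y)=\sum_{j\le i}\big(y-\log S_j(x,e^y)\big).$$
For $V_{x,\rho}$, the minors in Lemma 4.1 are power series in $u,v,s$ with coefficients in $\mathcal O(W)$. Hence
$$F_i(x,y)=\lim_{M\to\infty}\frac1M\sup_\nu\big(\log|c_{M,\nu}(x)|+m_{M,\nu}\,y\big),\tag{5.1}$$
with $c_{M,\nu}\in\mathcal O(W)$ and $m_{M,\nu}\in\mathbb Z_{\ge0}$.

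Similarly, let $G_\alpha$ be the matrix with entries $\mathbf e_j^*(\lambda^\alpha\nabla^\alpha\mathbf e_l/\alpha!)$. These matrices give the Taylor coefficients of the horizontal sections of $E^\vee$, and $E^\vee$ is trivial on a polydisc exactly when $E$ is. So
$$-\log R(x)=\max\Big(Ah(x),\ \limsup_{|\alpha|\to\infty}\frac{\log|G_\alpha(x)|}{|\alpha|}\Big).\tag{5.2}$$

**Lemma 5.2.** *The functions $S_i(x,\rho)$ and $R(x)$ are continuous.*

*Proof.* Near a given $(x_0,\rho_0)$, the modules $V_{x,\rho}$ are fibres of one projective module over an affinoid algebra $\mathcal O(W_0)\langle u/\rho_1,v/\rho_1,s^{\pm1}\rangle$. Here $W_0$ is an affinoid neighbourhood of $x_0$ and $\rho_0<\rho_1<\min_{W_0}\delta$. The Gauss norm of each element of this algebra is continuous in $(x,\rho)$. The same description holds after pushforward by $s\mapsto s^{p^a}$.

By density, some section of the pushforward is a cyclic vector at $(x_0,\rho_0)$. It stays cyclic nearby, and by Cramer's rule the coefficients of its equation have continuous norms. By (D2), the radii of the pushforward, truncated at $\omega$, are continuous near $(x_0,\rho_0)$.

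The rule (D3) is a continuous map on the compact space of multisets of given size in $[0,1]$. It is injective, since one can recover the largest radius first and then continue. For $c\ge\omega$, it carries truncation at $c$ to truncation at $c^p$. Hence $\min(S_i/\rho,\omega^{1/p^a})$ is continuous. Letting $a\to\infty$ shows that $S_i$ is continuous.

The maximum principle gives $|G_\alpha(x)|\le|G_\alpha(x_\rho)|$, so $S_1(x,\rho)\le R(x)$. Also, $S_1(x,\rho)=\rho$ whenever $\rho<R(x)$. If $\rho<R(x_0)$, these two facts give $\liminf_{x\to x_0}R(x)\ge\rho$. If $R(x_0)<\rho<\delta(x_0)$, they give $S_1(x,\rho)<\rho$, and hence $R(x)\le\rho$, near $x_0$. Together with $R\le\delta$, this proves that $R$ is continuous. ∎

## 6. A uniform bound on denominators

Let $K/k$ be complete, and let $K_\sigma$ be the Gauss completion of $K(s)$ with $\log|s|=\sigma$. Let $\mathbb D$ be the open unit disc with coordinate $w$. Call a map $\Phi:\mathbb D_{K_\sigma}\to W$ *linear* if its image lies in $Q$ and
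$$t\circ\Phi=a+bw,\qquad a,b\in K_\sigma^n,\quad b\ne0.$$

Put $\mathcal E=\Phi^*E$. Let $\mathcal E_0$ be the pullback of $E$ by $w\mapsto\Phi(0)$, and put
$$\mathcal M=\mathcal Hom(\mathcal E_0,\mathcal E).$$
Because $E$ is integrable, these modules carry commuting actions of $\partial_s$ and $\partial_w$. Let $J(\sigma,y)$ be the sum of the negative logarithms of the intrinsic radii of $\mathcal M$, for both derivations, at the Gauss point $\log|w|=y<0$.

**Lemma 6.1.** *There is an integer $N_0$, independent of $K$, $\sigma$ and the linear map $\Phi$, such that $J(\sigma,y)$ is $N_0$-Lipschitz in $y$. The same holds for the partial sums $f_1+\dots+f_i$ of $\mathcal E$ for the derivation $\partial_s$ alone.*

*Proof.* Over a completed algebraic closure of $K_\sigma$, consider the smooth curve
$$Y=\{(x,w)\in Z\times\mathbb A^1:\ t(x)=a+bw\}.$$
It is the preimage of a line under $t$, so its components have uniformly bounded degree. The map $\Phi$ embeds the disc in $Y^{\rm an}$.

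For a section $\mathbf e$ of $E$ on $W$, the chain rule gives
$$\sum_{i,j}\theta^{[i,j]}(\Phi^*\mathbf e)\,\xi^i\zeta^j=\sum_\alpha\Phi^*\Big(\frac{\nabla^\alpha\mathbf e}{\alpha!}\Big)\Xi^\alpha,\qquad \Xi=\sum_{(i,j)\ne(0,0)}\theta^{[i,j]}(a+bw)\,\xi^i\zeta^j .$$
The nonzero coefficients of $\Xi$ have the form $\theta_s^{[i]}a+(\theta_s^{[i]}b)w$ or $(\theta_s^{[i]}b)w$. They are regular functions on $Y$. Over $X$ they are bounded by $\max_l\|t_l\|_\beta$, because $\theta_s^{[i]}$ has norm at most $1$ on $K_\sigma$ and $bw=t(x)-a$.

Consequently $\theta^{[i,j]}(\Phi^*\mathbf e_l)$ extends to the part of $Y^{\rm an}$ over $X$. Its norm there is at most $c^{i+j+1}$, for a constant $c$ independent of $\Phi$. The same holds for the generators of $\mathcal E_0^\vee$, whose derivatives are constant along $Y$. By Leibniz's rule it holds for the generators $\mathbf e_j^*\otimes\mathbf e_l$ of $\mathcal M$.

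Thus the $M$-th approximant in Lemma 4.1 extends to a function $\psi_M$ on the part of $Y^{\rm an}$ over $X$. It is $1/M$ times the logarithm of the largest absolute value of finitely many analytic minors. The estimate above bounds $\psi_M$ uniformly from above. The minors involving no derivatives bound it uniformly from below, by compactness of $W$.

So $\psi_M$ is continuous, subharmonic and uniformly bounded. Lemma 2.2 bounds its slopes on the disc by a constant $N_0$. This Lipschitz bound passes to the limit. ∎

Now let $\mathcal A$ be an open annulus over $K$ with coordinate $s$. Let $\Phi:\mathcal A\times\mathbb D\to W$ be a morphism whose fibre over each point $\sigma$ of the skeleton is linear. Define $\mathcal E,\mathcal E_0,\mathcal M,J$ as above. We use two theorems of Kedlaya and Xiao, valid for any integrable connection on a polyannulus, about the functions $f_l(\sigma,y)$ attached to its intrinsic radii.

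* **(KX1)** Each partial sum $f_1+\dots+f_l$ is continuous and convex. The total sum is locally the maximum of finitely many affine functions with integer slopes [KX, Theorem 3.3.9].
* **(KX2)** If $f_1+\dots+f_l$ is affine and $f_l>f_{l+1}$ on an open rectangle, then the connection splits over the corresponding polyannulus as a direct sum separating the first $l$ radii from the others ([KX, §3.4]; also [Xi, Theorem 4.3.6]).

Let $e^{y_i(\sigma)}\le1$ be the $i$-th radius of convergence, at $w=0$, of $\mathcal E$ on the fibre $\mathbb D_{K_\sigma}$. Put $N_1=(2N_0)!$.

**Proposition 6.2.** *Suppose that $y_i$ is continuous and that the following condition holds.*

$(*)$ *For $y_i(\sigma)<y<0$, at most $r-i$ of the intrinsic $\partial_w$-radii of $\mathcal E$ at $(\sigma,y)$ equal $1$.*

*Then, on the set $\{y_i<0\}$, the function $y_i$ is locally piecewise affine with slopes in $\frac1{N_1}\mathbb Z$.*

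*Proof.* We first show that $J$ is not affine near any point $(\sigma_0,y_0)$ with $y_0=y_i(\sigma_0)<0$. Suppose that it is. Let $l$ be the number of nonzero $f_j(\mathcal M)$ at that point. By (KX1), the function $J-(f_1+\dots+f_l)$ is concave near the point. It is nonnegative and vanishes at the point, so it vanishes nearby.

By (KX2), over a small open rectangle around $(\sigma_0,y_0)$ we have $\mathcal M=\mathcal M'\oplus\mathcal M''$, where all radii of $\mathcal M'$ equal $1$ and all radii of $\mathcal M''$ are less than $1$. Let $\mathcal N$ be the image of the evaluation map $\mathcal M'\otimes\mathcal E_0\to\mathcal E$. It is a subconnection, so it has constant rank.

All the $\partial_w$-radii of $\mathcal N$ equal $1$, since $\mathcal E_0$ is trivial for $\partial_w$. Applying $(*)$ at $(\sigma_0,y)$ with $y>y_0$ gives $\operatorname{rank}\mathcal N\le r-i$.

Now take $y<y_0$, and let $\mathcal F$ be the Gauss field at $(\sigma_0,y)$. Let $H$ be the $K_{\sigma_0}$-space of $\partial_w$-horizontal sections of $\mathcal E$ on the disc $\log|w|<y_0$. It has dimension at least $r-i+1$. By integrability it is stable under $\partial_s$. So $H_{\mathcal F}=H\otimes\mathcal F$ has two embeddings compatible with both derivations: the natural one $\kappa:H_{\mathcal F}\to\mathcal E_{\mathcal F}$, and the embedding in $(\mathcal E_0)_{\mathcal F}$ given by evaluation at $w=0$.

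The second embedding gives a surjection $\mathcal M_{\mathcal F}\to\operatorname{Hom}(H_{\mathcal F},\mathcal E_{\mathcal F})$. The cokernel of its restriction to $\mathcal M'_{\mathcal F}$ is a quotient of $\mathcal M''_{\mathcal F}$, so it has no nonzero horizontal element. Hence the horizontal element $\kappa$ comes from $\mathcal M'_{\mathcal F}$. It follows that $\mathcal N_{\mathcal F}\supset\kappa(H_{\mathcal F})$, so $\operatorname{rank}\mathcal N\ge r-i+1$. This is a contradiction.

So the graph of $y_i$ lies in the corner locus of $J$. By (KX1) and Lemma 6.1, that locus is locally contained in finitely many lines $m_1\sigma+m_2y=c$, with $m_1,m_2\in\mathbb Z$ and $|m_2|\le2N_0$. A vertical line meets the graph at most once. By continuity, $y_i$ is locally piecewise affine, with slopes among the numbers $-m_1/m_2$. ∎

## 7. Proof of Theorem A

**Part 1.** By Lemma 5.2 and (5.2), the function $-\log R$ is continuous on $X'$ and subharmonic on curves. It remains to bound the denominators of its slopes.

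Let $\gamma:C\to Z$ be a morphism from a smooth curve. A dense open subset of any segment in $\gamma^{-1}(X')$ is covered by skeleta of open annuli $\mathcal A\subset\gamma^{-1}(X')$ on which $\delta\circ\gamma=|\varepsilon|$ for an invertible function $\varepsilon$. Over the Gauss completion $K$ of $k(v)$ with $|v_j|=1$, put
$$\Phi(s,w)=\gamma(s)\oplus\big(\varepsilon(s)vw\big).$$
By Lemma 5.1, $y_1=\log(R/\delta)$ along the skeleton, and this function is continuous.

Condition $(*)$ for $i=1$ is Dwork's transfer theorem [Ke1, Theorem 9.6.1]: if all intrinsic radii at $\log|w|=y$ equal $1$, the equation is trivial on the disc $\log|w|<y$. So Proposition 6.2 applies on $\{y_1<0\}$. On the interior of $\{y_1=0\}$, the slope of $y_1$ is zero. The union of these two open sets is dense.

Hence $-\log R$ has slopes in $\frac1{N_1}\mathbb Z$ on every curve. By Theorem B it is PL on $X'$, which contains $U$.

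**Part 2.** For $x\in X'$, choose $\varepsilon\in k$ with $|\varepsilon|=\delta(x)$. Apply the second assertion of Lemma 6.1 to $\Phi(w)=x\oplus\varepsilon(u+vs)w$, with $u,v,s$ generic of absolute value $1$ over $\mathcal H(x)$. It shows that $F_i(x,y)$ is $N_0$-Lipschitz in $y$. In particular, $F_i(x,y)-N_0y$ is nonincreasing in $y$.

On $X'\times\mathbb G_m^{\rm an}$, put $y^*=\min(\log|z|,\log\delta(x))$. For $c>0$, define
$$\Psi_c(x,z)=F_i(x,y^*-c)-N_0(y^*-c).$$
These functions are continuous, and as $c\to0$ they converge uniformly to a function $\Psi_0$.

We check that $\Psi_c$ is subharmonic on curves. On an affinoid domain $V$ of a curve, let $\tilde y$ be the harmonic function equal to $y^*-c$ on $\partial V$. Since $-y^*$ is subharmonic, $\tilde y\le y^*-c$. Therefore
$$\Psi_c\le F_i(x,\tilde y)-N_0\tilde y,$$
with equality on $\partial V$. By (5.1), the right side is bounded by the harmonic extension of its boundary values. So $\Psi_c$ is subharmonic.

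Next we bound the denominators. As in Part 1, it suffices to work on annuli where $y^*-c=\log|\varepsilon|$ for an invertible function $\varepsilon$. Write $\gamma$ for the map to $Z$. Over the Gauss completion of $k(u,v)$ with $|u_j|=|v_j|=1$, put
$$\Phi(s,w)=\gamma(s)\oplus\varepsilon(s)(u+vw).$$
The pair $(u+vw,v)$ is generic for the Gauss norm both at $w=0$ and at a generic point with $\log|w|=y<0$. By Lemma 5.1, the radii of convergence along the disc at all these points are the same numbers $S_j(\gamma(s),|\varepsilon|)/|\varepsilon|$.

Thus each $y_j$ is continuous. By (D1), the intrinsic $\partial_w$-radii at $(\sigma,y)$ are $\min(1,e^{y_j(\sigma)-y})$, so $(*)$ holds for every $j$. Since $F_i=-(y_1+\dots+y_i)$ along the skeleton, Proposition 6.2 and the density argument of Part 1 show that $\Psi_c$ has slopes in $\frac1{N_1}\mathbb Z$.

Both properties pass to $\Psi_0$, because a uniform limit of convex functions with slopes in $\frac1{N_1}\mathbb Z$ has such slopes. By Theorem B, applied to $Z\times\mathbb G_m$, the function $\Psi_0$ is PL. On $U\times\{0<|z|<1\}$, we have $F_i(x,\log|z|)=\Psi_0+N_0\log|z|$. Taking differences in $i$ proves Part 2. ∎

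## 8. Proof of Theorem C

Choose integers $0\le m_j\le n_j$, with $n_j$ strictly increasing, and $a,b\in\mathbb Z_p$, such that:

* every point of $[0,1]$ is an accumulation point of the ratios $\kappa_j=m_j/n_j$;
* $|m_j-a|\le e^{-jn_j}$ and $|n_j-b|\le e^{-jn_j}$.

This can be done inductively. The second condition only requires each pair to be congruent to the previous pair modulo a sufficiently high power of $p$, which leaves its ratio free to approximate any value. The second condition also forces $b\notin\mathbb Z$.

Choose $c_j\in k$ with $\log|c_j|=n_j(1-\kappa_j^2/2)$, and put
$$\eta=\sum_jc_js^{m_j}t^{n_j}.$$
When $\log|s|=\sigma\in[0,1]$, the radius of convergence $\rho(\sigma)$ of $\eta$ in $t$ satisfies
$$\log\rho(\sigma)=-\max_{0\le\kappa\le1}\big(1-\kappa^2/2+\kappa\sigma\big)=-1-\sigma^2/2.$$
On the other hand, $(s\partial_s-a)\eta$ and $(t\partial_t-b)\eta$ are entire.

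Choose $c\in k$ with $|c|=e^{-4}$, and put $T=\exp(-c\partial_t^2)$. For $\rho>e^{-2}$, the operator $T$ is an isometric automorphism of the space of functions on $|t|\le\rho$, because $\partial_t^{2m}/m!$ has norm at most $\rho^{-2m}$. Moreover,
$$P:=T(t\partial_t-b)T^{-1}=t\partial_t-2c\partial_t^2-b.$$

The functions $f=T(s\partial_s-a)\eta$ and $g=T(t\partial_t-b)\eta$ are entire, and they satisfy $Pf=(s\partial_s-a)g$. This identity is exactly the integrability condition for the system
$$dY_0=0,\qquad(s\partial_s-a)Y=fY_0,\qquad PY=gY_0 .$$
Written in the unknowns $(Y_0,Y,\partial_tY)$, the system is an integrable connection of rank $3$ on $(\mathbb G_m\times\mathbb A^1)^{\rm an}$.

Let $x=(s_0,0)$ with $\log|s_0|=\sigma$. For $e^{-2}<\rho<\rho(\sigma)$, the pair $(Y_0,Y)=(1,T\eta)$ is a solution on $D(x,\rho)$. Hence $R_3(x)\ge\rho(\sigma)$.

Conversely, take a solution on a closed polydisc about $x$ of radius $\rho>\rho(\sigma)$. Restrict it to $s=s_0$ and apply $T^{-1}$. This gives
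$$(t\partial_t-b)T^{-1}Y=Y_0\,(t\partial_t-b)\eta(s_0,t).$$
Since $b\notin\mathbb Z$, we get $T^{-1}Y=Y_0\,\eta(s_0,t)$ as formal series. The left side converges on $|t|\le\rho$, and $\eta(s_0,t)$ does not. So $Y_0=0$ and $Y(s_0,t)=0$, and the solution is zero. Hence $R_3(x)=\rho(\sigma)$. ∎
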